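\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\HH}{\mathbb H^3}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\bh}{\mathbf h}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title{Future stability of the open radiation-filled Friedmann universe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}
We prove that the radiation-filled Friedmann universe with spatial slices $\HH$ and zero cosmological constant is a future stable solution of the Einstein--Euler equations under irrotational perturbations, without symmetry. The expansion is decelerated and does not damp the fluid. Shocks are prevented by the dispersion of sound on hyperbolic space. We also treat every other linear equation of state with squared sound speed $0<K\le1$, and show that $K=1/3$ is the exact threshold. For $K<1/3$ the open universe is stable even with vorticity, and for $K>1/3$ it is unstable even without vorticity.

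\section{Introduction}

A basic question in cosmology is whether a homogeneous universe filled with a perfect fluid stays close to homogeneous when it is slightly perturbed. Without a cosmological constant, the evolution is given by the Einstein--Euler equations
\begin{align}\label{EE}
\Ric(\tilde g)-\tfrac12R(\tilde g)\tilde g=T,\qquad T=(1+K)\rho\,u^\flat\otimes u^\flat+K\rho\,\tilde g .
\end{align}
Here $\rho>0$ is the energy density, $u$ is the future directed unit velocity, and the pressure is $K\rho$ with $0<K\le1$. Radiation corresponds to $K=1/3$. Let $\gamma$ be the metric of curvature $-1$ on $\HH$. Up to a constant rescaling, the open Friedmann universe is the solution on $(0,\infty)\times\HH$ with metric $a^2\bar g$, density $\bar\rho$ and velocity $a^{-1}\partial_\eta$, where
\begin{align}\label{FLRW}
\bar g=-d\eta^2+\gamma,\qquad a=(\sinh\omega\eta)^{1/\omega},\qquad \omega=\tfrac{1+3K}2,\qquad \bar\rho=3a^{-3(1+K)} .
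\end{align}
For radiation, $a=\sqrt{t^2+2t}$ in terms of the proper time $t=\cosh\eta-1$. Thus the expansion is decelerated and $\int^\infty dt/a=\infty$.

On Minkowski space, arbitrarily small irrotational perturbations of a constant fluid can form shocks, by the work of Christodoulou \cite{Ch}. Fast expansion prevents this. With a positive cosmological constant, future stability was proved by Rodnianski, Speck \cite{RS} and Speck \cite{Sp1} for $0<K<1/3$, and by L\"ubbe, Valiente Kroon \cite{LV} for radiation. Without one, the models with \emph{compact} negatively curved slices are stable in vacuum (Andersson, Moncrief \cite{AM}), for dust (Fajman, Ofner, Wyatt \cite{FOW}) and for $0<K<1/3$ (Fajman, Ofner, Oliynyk, Wyatt \cite{FOOW}). Wang, Yuan \cite{WY} treated the noncompact Milne spacetime with scalar field matter, and Bernhardt, Fajman, Wyatt \cite{BFW} treated flat models with a polytropic fluid.

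For radiation without acceleration, the known results point to instability. The fluid equations are then conformally invariant, so the expansion gives no damping in the time $\eta$. Speck \cite{Sp2} showed that on a fixed spatially flat background, small perturbations can form shocks whenever $\int^\infty dt/a=\infty$; see also \cite{FOOW2}. For $K>1/3$, heuristic evidence of instability in expanding spacetimes was given in \cite{Re,Sp2}.

On the other hand, waves disperse faster on $\HH$ than on $\mathbb R^3$. The rate $|t|^{-3/2}$ is due to Metcalfe, Taylor \cite{MT} and Anker, Pierfelice \cite{AP}. For the shifted wave operator, linear estimates were obtained by Anker, Pierfelice, Vallarino \cite{APV}, and Dai, Wang \cite{DW} proved small data global existence for a class of quasilinear equations with no null condition.

We prove two theorems. The first shows that dispersion stabilizes the self-gravitating radiation fluid in (\ref{FLRW}). To our knowledge, it is the first nonlinear future stability theorem for a Friedmann universe filled with a perfect radiation fluid whose expansion is not accelerated. The second deals with vorticity and with the other values of $K$.

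Fix any $\eta_0>0$ and an even integer $N=2n\ge22$. An \emph{initial data set} is a smooth quadruple $\cI=(g_0,k_0,\rho_0,u_0)$ on $\HH$, consisting of the induced metric, the second fundamental form, the density and the pullback of $u^\flat$. It must satisfy the constraints, taken with respect to $g_0$:
\begin{align}\label{constr}
\begin{split}
R(g_0)+(\tr k_0)^2-|k_0|^2&=2\rho_0\big(1+(1+K)|u_0|^2\big),\\
\Div k_0-d\tr k_0&=-(1+K)\rho_0\sqrt{1+|u_0|^2}\;u_0 .
\end{split}
\end{align}
It is \emph{irrotational} if $d(\rho_0^{K/(1+K)}u_0)=0$. Let $r$ be the distance to a fixed point of $\HH$, and put $\|f\|_{H^l_\alpha}=\|(\cosh r)^\alpha f\|_{H^l}$. The distance of $\cI$ from the Friedmann data is
\begin{align*}
[\cI]_\alpha=\|g_0-a^2\gamma\|_{H^{N+1}_\alpha}+\|k_0-a'\gamma\|_{H^N_\alpha}+\|\rho_0-\bar\rho\|_{H^N_\alpha}+\|u_0\|_{H^N_\alpha},
\end{align*}
where $a$, $a'=da/d\eta$ and $\bar\rho$ are evaluated at $\eta_0$. We describe a perturbed solution by a symmetric tensor $h$ and a one form $\psi$ on spacetime:
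\begin{align}\label{form}
\tilde g=a^2(\bar g+h),\qquad (\rho/\bar\rho)^{\frac K{1+K}}u^\flat=-a\,(d\eta+\psi).
\end{align}

\begin{theorem}\label{main}
Let $K=1/3$, $\alpha>0$ and $0<\kappa<1$. There is $\eps_0>0$ with the following property. Let $\cI$ be an irrotational initial data set with $\eps:=[\cI]_\alpha\le\eps_0$. Then the future of the initial slice in the maximal globally hyperbolic development is a smooth solution of the form (\ref{form}) on $[\eta_0,\infty)\times\HH$. It is future causally geodesically complete, and
\begin{align}\label{est}
\|h\|_{H^{N+1}}+\|\partial_\eta h\|_{H^N}\lesssim\eps e^{-\kappa\eta},\qquad
\|\psi\|_{H^N}\lesssim\eps,\qquad \|\psi\|_{W^{n,\infty}}\lesssim\eps\eta^{-\frac32}.
\end{align}
Moreover, there is a solution of $\partial_\eta^2\phi_+=\frac13\Delta\phi_+$ whose spacetime differential satisfies $\|\psi-d\phi_+\|_{H^{N-1}}\lesssim\eps\eta^{-1/2}$.
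\end{theorem}

\begin{remark}
In the proper time of the background, the density contrast $\rho/\bar\rho-1$ is $O((\log t)^{-3/2})$ and $h=O(t^{-\kappa})$. Since $\eta_0$ is arbitrary, the data may be posed in the radiation dominated era. The background density need not be small.
\end{remark}

\begin{remark}
There are many admissible data. For example, take any smooth $g_0$ close to $a^2\gamma$ in $H^{N+2}_\alpha$, put $k_0=a'a^{-2}g_0$ and $u_0=0$, and define $\rho_0$ by the first equation in (\ref{constr}).
\end{remark}

The next theorem shows that Theorem \ref{main} is a borderline result.

\begin{theorem}\label{sharp}
{\rm(i)} Let $0<K<1/3$. There are $\eps_0,c>0$ such that every initial data set with $\eps:=[\cI]_0\le\eps_0$, irrotational or not, has a future causally geodesically complete development of the form (\ref{form}) on $[\eta_0,\infty)\times\HH$, and
\[
\|h\|_{H^{N+1}}+\|\partial_\eta h\|_{H^N}+\|\psi\|_{H^N}\lesssim\eps e^{-c\eta}.
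\]

{\rm(ii)} Let $K=1/3$. There are $\delta_*>0$ and a sequence of initial data sets, equal to the Friedmann data outside a fixed compact set and converging smoothly to them, with the following property. None of them launches a smooth solution (\ref{form}) on $[\eta_0,\infty)\times\HH$ with $|h|+|\psi|\le\delta_*$ and $\|\psi(\eta)\|_{W^{1,\infty}}\to0$.

{\rm(iii)} Let $1/3<K\le1$. There are $\alpha,c_*>0$ with the following property. For every $\eps>0$ there is an irrotational initial data set with $[\cI]_\alpha\le\eps$, equal to the Friedmann data outside a compact set, whose future development contains a point where
\begin{align}\label{acc}
|\nabla^{\tilde g}_uu|_{\tilde g}\ge c_*\Div_{\tilde g}u>0 .
\end{align}
\end{theorem}

\begin{remark}\label{iff}
The ratio of acceleration to expansion in (\ref{acc}) does not depend on coordinates. It vanishes for (\ref{FLRW}), and it is $O(\eps)$ everywhere for the solutions in Theorems \ref{main} and \ref{sharp}(i). Hence, for small $\alpha=\alpha(K)>0$, the open universe is stable under irrotational perturbations if and only if $K\le1/3$.
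\end{remark}

\begin{remark}
Part (ii) excludes decay, but it does not assert that a singularity forms. We do not know whether Theorem \ref{main} holds for $\alpha=0$. We have not tried to lower $N$.
\end{remark}

Theorem \ref{main} rests on two facts. First, there is a wave gauge in which the limiting linearized Einstein equations split into four damped wave equations, each with an exponentially decaying energy. The use of gauge source terms and gauge damping is taken from Ringstr\"om \cite{Ri}, and the correction of the energy is in the spirit of \cite{AM}. The decay survives a small exponential weight, which places the gravitational forcing of the fluid in $L^{p'}$ for some $p'<2$. Second, by the Kunze--Stein phenomenon, sound decays at the integrable rate $\eta^{-3/2}$ from $L^{p'}$ to $L^p$, however close $p>2$ is to $2$. This controls the quadratic terms that cause shocks in flat space.

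Parts (i) and (iii) of Theorem \ref{sharp} come from one fluid energy with a cross term of Shizuta--Kawashima type \cite{SK}. Because of the spectral gap of $\HH$, it decays to the future when $K<1/3$ and to the past when $K>1/3$. Part (ii) uses the classical conservation of helicity \cite{Mo}.

\medskip
\noindent{\bf Notation}
Greek indices run from $0$ to $3$, with $x^0=\eta$, and Latin indices are spatial. A prime on a function or tensor means $\partial_\eta$. The connection of $\bar g$ is $\nabla_\mu$. Without an index, $\nabla$, $\Div$ and $\Delta=\gamma^{ij}\nabla_i\nabla_j$ refer to $\gamma$. Spacetime tensors are split into spatial ones using $d\eta$. Their norms, and the $L^2$ product $\langle\cdot,\cdot\rangle$, are taken on $\HH$ at fixed time. We write $\langle t\rangle=(1+t^2)^{1/2}$ and
\begin{align*}
\beta=1-3K,\qquad \cH=a'/a=\coth\omega\eta,\qquad m=\cH^2-1=\tfrac13a^2\bar\rho .
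\end{align*}
Thus $\cH'=-\omega m$, and $m\lesssim e^{-(1+3K)\eta}$ for $\eta\ge\eta_0$. We put $\psi=\theta\,d\eta+v=(\theta,v)$, $\bh=(h,h',\nabla h)$ and
\begin{align*}
A_\alpha=\|\bh\|_{H^N_\alpha},\quad B_\alpha=\|\psi\|_{H^N_\alpha},\quad A=A_0,\quad B=B_0,\quad b=\|\psi\|_{W^{n,\infty}} .
\end{align*}
Constants may depend on $K,N,\eta_0,\kappa$. They may also depend on $\alpha$, unless we say otherwise.

\section{Preliminaries}

This section collects the analysis on $\HH$ that we need. Since $\HH$ has bounded geometry, the usual Sobolev embeddings and $L^2$ elliptic estimates hold for tensors. The following facts are well known; see \cite[Section 3]{APV} for (a) and \cite{Do} for (b).

\begin{lemma}\label{facts}
{\rm(a)} On functions, $-\Delta\ge1$, and $\Delta:W^{l+2,p}\to W^{l,p}$ is an isomorphism for $l\ge0$ and $1<p<\infty$.

{\rm(b)} A closed and divergence free one form in $L^2(\HH)$ is zero.
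\end{lemma}

For $0\le\alpha\le1$, the weight $w=(\cosh r)^\alpha$ satisfies
\begin{align}\label{weight}
|\nabla^jw|\le C_j\,\alpha w\qquad(j\ge1).
\end{align}
Spheres have area $4\pi\sinh^2r$, so H\"older's inequality gives
\begin{align}\label{embed}
H^l_\alpha\subset W^{l,p'}\qquad\text{if}\quad \tfrac1{p'}=\tfrac12+\tfrac1q,\quad \alpha q>2 .
\end{align}

A \emph{smooth function} of tensors will mean a smooth map, defined near the origin, which has the same expression in every $\gamma$-orthonormal frame at every point. It may also depend smoothly on the parameter $\cH\in[1,\cH(\eta_0)]$.

\begin{lemma}\label{prod}
Let $G$ be a smooth function, let $l\ge2$, and let $V_1,V_2$ be small in $H^l$. Uniformly in $\alpha$,
\begin{align*}
\|G(V_1,V_2)\|_{H^l_\alpha}&\lesssim\|V_1\|_{H^l_\alpha}&&\text{if }G(0,\cdot)=0,\\
\|G(V_1)\|_{H^l_\alpha}&\lesssim\|V_1\|_{H^l}\|V_1\|_{H^l_\alpha}&&\text{if $G$ vanishes to second order at $0$.}
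\end{align*}
For arbitrary $V_1,V_2$ and $i,j\le N$ with $i+j\le N+1$,
\begin{align}\label{leib}
\|\nabla^iV_1\otimes\nabla^jV_2\|_{L^2}\lesssim\|V_1\|_{W^{n,\infty}}\|V_2\|_{H^N}+\|V_1\|_{H^N}\|V_2\|_{W^{n,\infty}} .
\end{align}
\end{lemma}
\begin{proof}
Write $G=G_1\cdot V_1$ with $G_1$ smooth, put the weight on $V_1$, and use Moser's estimate in the algebra $H^l$. In the second case $G_1(0)=0$. For (\ref{leib}), note that $\min(i,j)\le n$.
\end{proof}

Let $D=\sqrt{-\Delta}$ on functions. Sharper forms of the next estimate are proved in \cite{MT,AP}. We can afford to lose derivatives, and then the Kunze--Stein argument of \cite{APV,AP} is short.

\begin{lemma}\label{disp}
Let $2<p<\infty$, $j\in\{-1,0,1\}$, and let $l\ge0$ be even. Then
\[
\|D^je^{itD}f\|_{W^{l,p}}\lesssim_{p,l}\langle t\rangle^{-\frac32}\|f\|_{W^{l+6,p'}} .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{facts}(a), it is enough to bound $D^{-s}e^{itD}$ from $L^{p'}$ to $L^p$ for $s\in\{5,6,7\}$. This operator is convolution with the radial function
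\[
\mathcal K_t(r)=\frac1{2\pi^2\sinh r}\int_0^\infty e^{it\langle\lambda\rangle}\langle\lambda\rangle^{-s}\lambda\sin(\lambda r)\,d\lambda .
\]
The integral is $O(r)$ for all $t$. For $|t|\ge1$ put $E(\lambda)=\int_0^\lambda e^{it\langle\xi\rangle}d\xi$. Van der Corput's lemma gives $|E(\lambda)|\lesssim|t|^{-1/2}\langle\lambda\rangle^{3/2}$. After two integrations by parts, the integral equals
\[
\frac1{it}\int_0^\infty E(\lambda)\,\partial_\lambda^2\big(\langle\lambda\rangle^{1-s}\sin\lambda r\big)\,d\lambda=O\big(|t|^{-\frac32}r(1+r)\big).
\]
Hence $|\mathcal K_t(r)|\lesssim\langle t\rangle^{-3/2}(1+r)^2e^{-r}$.

For a radial kernel $\mathcal K$, Schur's test with the spherical function $r/\sinh r$ gives the Herz form of the Kunze--Stein inequality,
\[
\|f*\mathcal K\|_{L^2}\le4\pi\|f\|_{L^2}\int_0^\infty|\mathcal K(r)|\,r\sinh r\,dr .
\]
So the part of $\langle t\rangle^{3/2}\mathcal K_t$ in $\{R-1\le r<R\}$ has norm $O(R^3)$ on $L^2$, and norm $O(R^2e^{-R})$ from $L^1$ to $L^\infty$. By interpolation, its norm from $L^{p'}$ to $L^p$ is $O(R^3e^{-(1-2/p)R})$. Now sum over the integers $R\ge1$.
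\end{proof}

\section{Proof of Theorem 1.1}

The five lemmas of this section hold for all $0<K\le1$. Put $g=\bar g+h$, $W=d\eta+\psi$ and $X=-g^{\mu\nu}W_\mu W_\nu$, and raise spacetime indices with $g$. Then (\ref{form}) says that
\[
\rho=\bar\rho X^{\frac{1+K}{2K}},\qquad u^\mu=-a^{-1}X^{-\frac12}W^\mu .
\]
The Euler equations $\Div_{\tilde g}T=0$ are equivalent to $\Div_{\tilde g}(\rho^{1/(1+K)}u)=0$ and $\iota_ud(\rho^{K/(1+K)}u^\flat)=0$. In our variables they read
\begin{align}\label{euler}
\nabla^g_\mu\big(X^{\frac{1-K}{2K}}W^\mu\big)=0,\qquad \iota_u\,d(a^\beta W)=0 .
\end{align}
Expanding, these are $e=0$ and $e_\nu=0$, where
\begin{align*}
e&=\Big(g^{\mu\lambda}-\frac{1-K}{KX}W^\mu W^\lambda\Big)\nabla^g_\mu W_\lambda,\\
e_\nu&=W^\mu(\nabla^g_\mu W_\nu-\nabla^g_\nu W_\mu)+\beta\cH(W^0W_\nu+X\delta^0_\nu).
\end{align*}
Since $W^\nu e_\nu=0$ identically, (\ref{euler}) is equivalent to $W^\nu e-e^\nu=0$, that is, to
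\begin{align}\label{R2}
\begin{split}
&\cS^{\mu\nu\lambda}\nabla^g_\mu W_\lambda=\beta\cH(W^0W^\nu+Xg^{0\nu}),\\
&\cS^{\mu\nu\lambda}=g^{\mu\nu}W^\lambda+g^{\mu\lambda}W^\nu-g^{\nu\lambda}W^\mu-\frac{1-K}{KX}W^\mu W^\nu W^\lambda .
\end{split}
\end{align}
The matrices $\cS^\mu=(\cS^{\mu\nu\lambda})_{\nu,\lambda}$ are symmetric (compare \cite{RuS}). At $h=0$, $\psi=0$ we have $\cS^0=\mathrm{diag}(K^{-1},\gamma^{-1})>0$.

The connections of $g$ and $\bar g$ differ by the tensor $\Gamma^\lambda_{\mu\nu}=\frac12g^{\lambda\sigma}(\nabla_\mu h_{\nu\sigma}+\nabla_\nu h_{\mu\sigma}-\nabla_\sigma h_{\mu\nu})$. Let $\Gamma^\lambda=g^{\mu\nu}\Gamma^\lambda_{\mu\nu}$. Our gauge condition is $Z=0$, where
\[
Z_\mu=g_{\mu\lambda}\Gamma^\lambda-2h_{0\mu}.
\]
We replace the trace reversed Einstein equations by
\begin{align}\label{R1}
\Ric(\tilde g)_{\mu\nu}-\nabla^g_{(\mu}Z_{\nu)}+Z_0\,g_{\mu\nu}
=3mX^{\frac{1+K}{2K}}\Big(\frac{1+K}XW_\mu W_\nu+\frac{1-K}2g_{\mu\nu}\Big).
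\end{align}
We call (\ref{R2})--(\ref{R1}) the reduced system. Let $L=-\Delta+M$, where $M$ multiplies $h_{00}$, $h_{0i}$, the pure trace part of $h_{ij}$ and the trace free part of $h_{ij}$ by
\begin{align}\label{masses}
4,\qquad2,\qquad4,\qquad-2
\end{align}
respectively. Also let $J(\theta,v)=(K\Div v,\nabla\theta)$.

\begin{lemma}\label{structure}
For small $\bh$ and $\psi$, the reduced system has the form
\begin{align}
h''+2h'+Lh&=2\pi^i(h)\nabla_ih'+\pi^{ij}(h)\nabla_i\nabla_jh+F_0(\bh)+mF_1(\bh,\psi),\label{heq}\\
\psi'-J\psi+\beta(0,v)&=\Pi^i(h,\psi)\nabla_i\psi+f_0(\bh,\psi)+\beta f_1(\psi)+\beta mf_2(\psi).\label{peq}
\end{align}
The functions $\pi,\Pi,F_i,f_i$ are smooth and vanish at the origin. Moreover, $F_0$ and $f_1$ vanish to second order, $f_0(0,\psi)=0$, and
\[
\pi^i=-g^{0i}/g^{00},\qquad \pi^{ij}=-g^{ij}/g^{00}-\gamma^{ij},\qquad \cS^0(J+\Pi^i\nabla_i)=-\cS^i\nabla_i .
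\]
\end{lemma}
\begin{proof}
As in every wave gauge, the second order terms of (\ref{R1}) are $-\frac12g^{\lambda\sigma}\nabla_\lambda\nabla_\sigma h$. By the conformal formula (\ref{conf}) of the Appendix and $\cH'=-\omega(\cH^2-1)$, the other terms are smooth functions of $(\cH,\bh,\psi)$. The pair $(h,\psi)=(0,0)$ solves the equation for every $\cH\ge1$, since (\ref{FLRW}) solves (\ref{EE}). Multiply by $-2/g^{00}$. The resulting equation differs from the one with $\cH=1$ by $\cH-1=m/(\cH+1)$ times a smooth function vanishing at the origin. For $\cH=1$ it does not contain $\psi$, and by Lemma \ref{lin} its linear part is $h''+2h'+Lh$. This proves (\ref{heq}).

In (\ref{R2}) we have $\nabla^g_\mu W_\lambda=\nabla_\mu\psi_\lambda-\Gamma^\sigma_{\mu\lambda}W_\sigma$. Multiply by $(\cS^0)^{-1}$. At $h=0$, $\psi=0$, the only nonzero entries of $\cS^i$ are $\cS^{ij0}=\cS^{i0j}=-\gamma^{ij}$, which gives $J$. When $\bh=0$, the terms without derivatives of $\psi$ equal $\beta\cH\big(-(0,v)+O(|\psi|^2)\big)$. They give $-\beta(0,v)+\beta f_1+\beta mf_2$, and $f_0$ is the remainder.
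\end{proof}

Below, $\delta_0>0$ is a sufficiently small constant independent of $\alpha\in[0,1]$. A \emph{small solution} is a smooth solution of the reduced system on a subinterval of $[\eta_0,\infty)$, with $(\bh,\psi)$ continuous in $H^N_\alpha$ and $A+B\le\delta_0$.

\begin{lemma}\label{local}
An initial data set close to the Friedmann data at a time $\eta_1\ge\eta_0$ determines data $(\bh,\psi)(\eta_1)$ for the reduced system. If $\eta_1=\eta_0$, they satisfy $A_\alpha+B_\alpha\lesssim[\cI]_\alpha$. They launch a small solution which solves (\ref{EE}), and which can be continued in either time direction as long as $A+B\le\delta_0/2$. Perturbations travel with bounded speed. If the data are irrotational, then $d(a^\beta W)=0$.
\end{lemma}
\begin{proof}
This is the standard wave gauge argument \cite{CB}. At $\eta_1$ put
\[
h_{0\mu}=0,\qquad g_{ij}=a^{-2}(g_0)_{ij},\qquad h'_{ij}=2a^{-1}(k_0)_{ij}-2\cH g_{ij},
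\]
and define $\psi$ by (\ref{form}). The condition $Z=0$ then determines
\[
h'_{00}=-g^{ij}h'_{ij},\qquad h'_{0k}=g^{ij}\big(\nabla_ih_{jk}-\tfrac12\nabla_kh_{ij}\big).
\]
The bound on the data follows from Lemma \ref{prod}.

Equations (\ref{heq})--(\ref{peq}) form a symmetrizable hyperbolic system for $(\bh,\psi)$, with coefficients bounded uniformly for $\eta\ge\eta_0$. The local theory \cite[Chapter 16]{Ta} applies on all unit balls of $\HH$ with the same constants. The local solutions patch together by finite speed of propagation. The squares of their $H^N$ bounds can be summed against the slowly varying weight $w^2$. This gives existence, smoothness and continuation.

By (\ref{R2}), $\Div_{\tilde g}T=0$. The Bianchi identity applied to (\ref{R1}) therefore gives a linear homogeneous wave equation for $Z$. At $\eta_1$ we have $Z=0$, and comparing (\ref{R1}) with the constraints gives $Z'=0$. So $Z=0$, and (\ref{EE}) holds.

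Finally, $\Omega=d(a^\beta W)$ is closed and $\iota_u\Omega=0$. Hence the flow of $u$ preserves $\Omega$, and $\Omega$ vanishes if its pullback to one slice does.
\end{proof}

We turn to the energy estimates. Integrations by parts are justified by spatial cutoffs, since every flux is controlled by $A_\alpha$ and $B_\alpha$. Differential inequalities hold almost everywhere.

\begin{lemma}\label{metric}
Let $0<\kappa<1$ and $0\le\alpha\le1$. For every small solution there is an energy $\cE\sim A_\alpha$ such that
\begin{align}\label{Eineq}
-(2-\kappa)\cE-C\mathcal R\le\cE'\le-\kappa\cE+C\mathcal R,\qquad \mathcal R=(\alpha+A+m)A_\alpha+mB_\alpha .
\end{align}
The constants do not depend on $\alpha$.
\end{lemma}
\begin{proof}
For $0\le j\le n$ let $U=U_j=\Delta^j(wh)$. The operator $M$ is parallel, so $\Delta$ commutes with $L$. Therefore
\[
U''+2U'+LU=2\pi^i\nabla_iU'+\pi^{ik}\nabla_i\nabla_kU+F,\qquad\|F\|_{L^2}\lesssim\mathcal R .
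\]
Indeed, commuting with $w$ costs $\alpha A_\alpha$ by (\ref{weight}). Commuting $\Delta^j$ with the $\pi$ terms costs $AA_\alpha$ by (\ref{leib}). The terms $F_0$ and $mF_1$ are bounded by Lemma \ref{prod}.

Put $Y=Y_j=U'+\kappa U$ and $L_\kappa=L-2\kappa+\kappa^2$. By Lemma \ref{coercive}, $L\ge1$ and $\langle LU,U\rangle\sim\|U\|_{H^1}^2$. In particular $L_\kappa\ge(1-\kappa)^2L$. By elliptic regularity and the smallness of $\pi$,
\[
\cE^2:=\sum_{j=0}^n\Big(\|Y_j\|_{L^2}^2+\langle L_\kappa U_j,U_j\rangle+\langle\pi^{ik}\nabla_iU_j,\nabla_kU_j\rangle\Big)\sim A_\alpha^2 .
\]
We have $U'=Y-\kappa U$ and
\[
Y'=-(2-\kappa)Y-L_\kappa U+2\pi^i\nabla_iY+\nabla_i(\pi^{ik}\nabla_kU)+O_{L^2}(\mathcal R).
\]
Differentiate $\cE^2$ and integrate by parts. The top order terms cancel, and $|\pi|+|\pi'|+|\nabla\pi|\lesssim A$. We obtain
\[
(\cE^2)'=-2\sum_j\Big((2-\kappa)\|Y_j\|^2_{L^2}+\kappa\langle L_\kappa U_j,U_j\rangle\Big)+O(\mathcal R\cE),
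\]
which gives both inequalities.
\end{proof}

\begin{lemma}\label{fluid}
Let $0\le\alpha\le1$. For every small solution there are an energy $\cF\sim B_\alpha$ and a function $\mathfrak d(\eta)\ge c_0>0$ such that
\begin{align}\label{Fineq}
|\cF'+\beta\,\mathfrak d\,\cF|\lesssim A_\alpha+(\alpha+A+B+m)B_\alpha .
\end{align}
The constants do not depend on $\alpha$. If $\alpha=0$ and $K=1/3$, then
\begin{align}\label{Frad}
|\cF'|\lesssim A+bB .
\end{align}
\end{lemma}
\begin{proof}
Let $\Psi=w\psi=(\Theta,V)$. By (\ref{peq}), (\ref{weight}) and Lemma \ref{prod},
\begin{align}\label{Psi}
\Psi'=J\Psi-\beta(0,V)+\Pi^i\nabla_i\Psi+f,\qquad
\|f\|_{H^N}\lesssim A_\alpha+\big(\alpha+|\beta|(B+m)\big)B_\alpha .
\end{align}
Let $\Lambda=1+dd^*+d^*d$ act on functions and one forms on $\HH$. It commutes with $J$, and $\|\Lambda^n\Psi\|_{L^2}\sim B_\alpha$. We have $\|\Pi\|_{W^{n,\infty}}\lesssim A+b$ and $\|\Pi\|_{H^N}\lesssim A+B$. So by (\ref{leib}), both $\|[\Lambda^n,\Pi^i\nabla_i]\Psi\|_{L^2}$ and $\|\Pi^i\nabla_i\Psi\|_{H^{N-1}}$ are $O(\mathcal Q)$, where
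\[
\mathcal Q=(A+b)B_\alpha+(A+B)\|\Psi\|_{W^{n,\infty}}+\|f\|_{H^N}.
\]
Put $y_1=\|\Lambda^n\Theta\|_{L^2}$ and $y_2=\|\Lambda^nV\|_{L^2}$. Apply $\Lambda^n$ to (\ref{Psi}) and pair with $\cS^0\Lambda^n\Psi$. The matrices $\cS^\mu$ are symmetric, and $|\nabla_\mu\cS^\mu|\lesssim A+b$ by (\ref{peq}). Hence
\begin{align}\label{basic}
\langle\cS^0\Lambda^n\Psi,\Lambda^n\Psi\rangle'=-2\beta y_2^2+O(\mathcal QB_\alpha).
\end{align}

Next consider $I=\langle\Lambda^nV,\Lambda^{n-1}\nabla\Theta\rangle$, so that $|I|\le y_1y_2$. As a bilinear form in $(V,\Theta)$, it is bounded on $H^N\times H^{N-1}$ and on $H^{N-1}\times H^N$. Thus $I'=I_1+O(\mathcal QB_\alpha)$, where
\[
I_1=\langle\Lambda^n\Theta,-\Delta\Lambda^{n-1}\Theta\rangle-\beta I-K\langle\Lambda^nV,dd^*\Lambda^{n-1}V\rangle .
\]
On functions $-\Delta\ge\frac12\Lambda$ by the spectral gap, and on one forms $0\le dd^*\le\Lambda$. Since $|\beta|\le2$ and $K\le1$,
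\[
I_1\ge\tfrac12y_1^2-2y_1y_2-y_2^2\ge\tfrac14y_1^2-5y_2^2 .
\]
Define $\cF^2=\langle\cS^0\Lambda^n\Psi,\Lambda^n\Psi\rangle-\frac\beta5I$. Then $\cF\sim B_\alpha$, and (\ref{basic}) gives
\[
(\cF^2)'=-\beta\big(2y_2^2+\tfrac15I_1\big)+O(\mathcal QB_\alpha),\qquad 2y_2^2+\tfrac15I_1\ge y_2^2+\tfrac1{20}y_1^2\gtrsim\cF^2 .
\]
Therefore $|\cF'+\beta\mathfrak d\cF|\lesssim\mathcal Q$ with $\mathfrak d\ge c_0$. Now (\ref{Fineq}) follows from Sobolev embedding. If $\alpha=\beta=0$, then $\mathcal Q\lesssim A+bB$, which gives (\ref{Frad}).
\end{proof}

\begin{lemma}\label{complete}
A small solution of (\ref{EE}) on $[\eta_0,\infty)\times\HH$ is future causally geodesically complete. It is the whole future of the initial slice in the maximal globally hyperbolic development.
\end{lemma}
\begin{proof}
A causal vector $\xi$ satisfies $|\xi|\lesssim|\xi^0|$ and $g^{00}g(\xi,\xi)\le(\xi^0)^2$. By the first bound, the slices are Cauchy hypersurfaces. The Hessian of $\eta$ with respect to $\tilde g$ is
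\[
-\Gamma^0_{\mu\nu}-2\cH\delta^0_\mu\delta^0_\nu+\cH g^{00}g_{\mu\nu}.
\]
So along an affinely parametrized future causal geodesic, $\ddot\eta\le(CA-\cH)\dot\eta^2\le0$. Its velocity is then bounded in the complete metric $d\eta^2+\gamma$, and it is defined for all positive parameters. Every point in the future of the initial slice in the maximal development is reached by a timelike geodesic from that slice. This proves the second assertion.
\end{proof}

We now specialize to radiation, where $\beta=0$ and $m\lesssim e^{-2\eta}$. The hypothesis of Theorem \ref{main} only becomes weaker when $\alpha$ decreases, so we may take $\alpha$ small.

\begin{proposition}\label{apriori}
Let $K=1/3$. For every sufficiently small $\alpha>0$ there is $\delta\in(0,\delta_0/2)$ with the following property. Suppose that the solution launched at $\eta_0$ by irrotational data with $[\cI]_\alpha=\eps$ satisfies $A+B\le\delta$ on $[\eta_0,\eta_1]$. Then (\ref{est}) holds on this interval, with constants independent of $\eta_1$ and $\eps$.
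\end{proposition}
\begin{proof}
{\bf Step 1. Weighted decay of the metric.}
Use Lemmas \ref{metric} and \ref{fluid} with weight $\alpha$ and with $1/2$ in place of $\kappa$. Let $z=C_1\cE+\cF$, where $C_1$ is so large that $-\frac12C_1\cE$ absorbs the term $A_\alpha$ in (\ref{Fineq}). Then
\[
z'\le C(\alpha+\delta+m)z,\qquad \cE'\le\big(-\tfrac12+C(\alpha+\delta)\big)\cE+Cmz,
\]
with $C$ independent of $\alpha$ and $\delta$. Fix $\alpha\le1/2$ with $C\alpha\le1/8$, and require $C\delta\le1/8$. Since $m$ is integrable, the first inequality gives $z\lesssim\eps e^{\eta/4}$. The second then gives
\begin{align}\label{Adecay}
A\lesssim A_\alpha\lesssim\eps e^{-\eta/4}.
\end{align}

\noindent{\bf Step 2. The acoustic potential.}
By Lemma \ref{local}, $d\psi=dW=0$. So $v$ is closed on each slice and $v'=\nabla\theta$. Let $\phi_0=\Delta^{-1}\Div v(\eta_0)$. Lemma \ref{facts}(b) shows that $v(\eta_0)=\nabla\phi_0$. Thus $\phi=\phi_0+\int_{\eta_0}^\eta\theta$ satisfies $\psi=(\phi',\nabla\phi)$. The time component of (\ref{peq}) becomes
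\begin{align}\label{wave}
\phi''-\tfrac13\Delta\phi=\cN_1+\cN_2,
\end{align}
where $\cN_1$ is the time component of $\Pi^i(0,\psi)\nabla_i\psi$. The term $\cN_2$ is a smooth function of $(\bh,\psi,\nabla\psi)$ which vanishes for $\bh=0$.

Fix $q>2/\alpha$ and define $p$ by $1/p=1/2-1/q$. Then $2<p<4<q$. Set
\[
P(\eta)=\|\psi(\eta)\|_{W^{n+2,p}},\qquad\text{so that}\qquad b+\|\psi\|_{W^{n,q}}\lesssim P\lesssim B .
\]
A derivative of $\cN_1$ of order at most $N-1$ is bounded by a sum of products of at least two factors $|\nabla^{j}\psi|$, of total order at most $N$. All factors except the highest have order at most $n$. Put the highest in $L^2$, one other in $L^q$, and the rest in $L^\infty$. For $\cN_2$ use (\ref{embed}), Lemma \ref{prod} and (\ref{Adecay}). The result is
\begin{align}\label{source}
\|\cN_1+\cN_2\|_{W^{N-1,p'}}\lesssim BP+A_\alpha\lesssim\delta P+\eps e^{-\eta/4}.
\end{align}

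\noindent{\bf Step 3. Dispersion.}
Let $l$ be the even number in $\{n+3,n+4\}$. Since $n\ge11$, we have $l+6\le N-1$. By (\ref{embed}) and Lemma \ref{facts}(a), $\phi(\eta_0)$ and $\phi'(\eta_0)$ are $O(\eps)$ in $W^{l+6,p'}$. Also $P\lesssim\|\phi\|_{W^{l,p}}+\|\phi'\|_{W^{l,p}}$. Duhamel's formula for (\ref{wave}), Lemma \ref{disp} and (\ref{source}) now give
\[
P(\eta)\lesssim\eps\eta^{-\frac32}+\int_{\eta_0}^\eta\langle\eta-s\rangle^{-\frac32}\big(\delta P(s)+\eps e^{-s/4}\big)\,ds,
\]
with a constant independent of $\delta$. We have $\int_{\eta_0}^\eta\langle\eta-s\rangle^{-3/2}s^{-3/2}ds\lesssim\eta^{-3/2}$. So the finite number $P_*=\sup_{[\eta_0,\eta_1]}\eta^{3/2}P(\eta)$ satisfies $P_*\lesssim\eps+\delta P_*$. For small $\delta$ we conclude that
\begin{align}\label{bdecay}
b\lesssim P\lesssim\eps\eta^{-\frac32}.
\end{align}

\noindent{\bf Step 4. The unweighted energies.}
Now use the energies with weight $0$. By (\ref{Adecay}) and (\ref{bdecay}), $\int(A+b)\,d\eta\lesssim\eps$. Hence (\ref{Frad}) gives $B\lesssim\eps$. Then (\ref{Eineq}), with the given $\kappa$, yields
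\[
(e^{\kappa\eta}\cE)'\le C(A+m)\,e^{\kappa\eta}\cE+C\eps\,me^{\kappa\eta}.
\]
The functions $A$, $m$ and $me^{\kappa\eta}$ have bounded integrals, so $A\lesssim\eps e^{-\kappa\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\eps_0\ll\delta$, Proposition \ref{apriori} improves the bound $A+B\le\delta$ to $A+B\le\delta/2$. By continuity and Lemma \ref{local}, the solution is global and satisfies (\ref{est}). Lemma \ref{complete} gives the geometric assertions.

By (\ref{leib}) and Lemma \ref{prod}, $\|\cN_1+\cN_2\|_{H^{N-1}}\lesssim bB+A\lesssim\eps\eta^{-3/2}$. So
\[
\phi_+(\eta)=\phi(\eta)+\int_\eta^\infty\frac{\sin\big((\eta-s)D/\sqrt3\big)}{D/\sqrt3}(\cN_1+\cN_2)(s)\,ds
\]
is a free wave, and $\|\phi-\phi_+\|_{H^N}+\|\phi'-\phi_+'\|_{H^{N-1}}\lesssim\eps\eta^{-1/2}$.
\end{proof}

\section{Proof of Theorem 1.2}

We take the three parts in order. In this section Lemma \ref{metric} is used with $\kappa=1/2$, and $\varphi\in C_c^\infty(\HH)$ is a fixed nonzero real function.

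\subsection{Stability for $K<1/3$}

Here $\beta>0$. Take $\alpha=0$, assume that $A+B\le\delta$ on $[\eta_0,\eta_1]$, and let $z=C_1\cE+\cF$. For large $C_1$, (\ref{Eineq}) and (\ref{Fineq}) give
\[
z'\le-\tfrac14C_1\cE-c_0\beta\cF+C(\delta+m)z\le(-c+Cm)z,
\]
provided that $\delta$ is small. Thus $A+B\lesssim\eps e^{-c\eta}$. For $\eps_0\ll\delta$ this improves the assumption. Lemmas \ref{local} and \ref{complete} finish the proof of (i).

\subsection{Radiation with vorticity}

\begin{lemma}\label{helicity}
Let $K=1/3$ and let $\delta_*$ be small. Consider a smooth solution (\ref{form}) of (\ref{EE}) on $[\eta_0,\infty)\times\HH$ with $|h|+|\psi|\le\delta_*$. If $v(\eta_0)$ has compact support and $\|\psi(\eta)\|_{W^{1,\infty}}\to0$, then the helicity $\int_{\HH}v\wedge dv$ vanishes at $\eta_0$.
\end{lemma}
\begin{proof}
Let $\Sigma_\eta\subset\{\eta\}\times\HH$ be the image of the support of $v(\eta_0)$ along the flow lines of $u$. By (\ref{euler}), the flow preserves $dW$, so at time $\eta$ this form is supported in the compact set $\Sigma_\eta$. The four form $dW\wedge dW$ is annihilated by $\iota_u$, and hence is zero. By Stokes' theorem for $W\wedge dW$, the helicity is constant.

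The first equation in (\ref{euler}) shows that the flux of $XW^\mu$ through $\Sigma_\eta$ is constant. Its absolute value is comparable to the $\gamma$-volume of $\Sigma_\eta$, which is therefore bounded. So the helicity is $O(\|\psi(\eta)\|^2_{W^{1,\infty}})$, and it must be zero.
\end{proof}

It remains to construct data with nonzero helicity. In the half space model $\gamma=x_3^{-2}|dx|^2$, define the trace free symmetric tensor
\[
\tau=\lambda^{-1}\varphi\,(dx_3\otimes\zeta+\zeta\otimes dx_3),\qquad \zeta=\sin(\lambda x_3)\,dx_1-\cos(\lambda x_3)\,dx_2 .
\]
For large $\lambda$,
\[
\Div\tau=x_3^2\varphi\,\big(\cos(\lambda x_3)\,dx_1+\sin(\lambda x_3)\,dx_2\big)+O(\lambda^{-1}),
\]
and the first derivatives of the error are $O(1)$. Hence
\[
\int\Div\tau\wedge d\Div\tau=-\lambda\int x_3^4\varphi^2\,dx+O(1).
\]
Fix $\lambda$ so that this number is not zero.

For small $\delta$, put $g_0=a^2\gamma$ and $k_0=a'\gamma+\delta\tau$. At each point, the right sides of (\ref{constr}) define a local diffeomorphism in the variables $(\rho_0,u_0)$ near $(\bar\rho,0)$. So (\ref{constr}) determines $(\rho_0,u_0)$, smoothly in $\delta$, and they equal $(\bar\rho,0)$ outside the support of $\varphi$. The second constraint gives $v(\eta_0)=c_1\delta\Div\tau+O(\delta^2)$ in $C^1$, with a constant $c_1\ne0$. The helicity is thus nonzero for small $\delta\neq0$, and Lemma \ref{helicity} proves (ii).

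\subsection{Instability for $K>1/3$}

Here $\beta<0$ and $m\lesssim e^{-2\eta}$. We prescribe a perturbation of fixed size at a late time $\eta_1$ and solve backwards. All constants are independent of $\eta_1$. At time $\eta_1$, put
\[
\chi=\delta\,m(\eta_1)\varphi,\qquad g_0=a^2e^{2\chi}\gamma,\qquad k_0=\cH a^{-1}g_0,\qquad u_0=0 .
\]
The second constraint holds, and the first defines $\rho_0$. Since $R(e^{2\chi}\gamma)=-e^{-2\chi}(6+4\Delta\chi+2|\nabla\chi|^2)$, we get
\begin{align}\label{contrast}
\frac{\rho_0}{\bar\rho}=1+\frac{6+R(e^{2\chi}\gamma)}{6m}=1+\frac23\delta\,(3-\Delta)\varphi+O(\delta^2)
\end{align}
in every $C^l$ norm. The error is supported in the support of $\varphi$. By the formulas in the proof of Lemma \ref{local}, uniformly for $0\le\alpha\le1$,
\begin{align}\label{final}
A_\alpha(\eta_1)\lesssim\delta e^{-2\eta_1},\qquad B_\alpha(\eta_1)\lesssim\delta .
\end{align}

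On this slice $u$ is the unit normal, so $\Div_{\tilde g}u=\tr k_0=3\cH/a$. The Euler equations give $|\nabla^{\tilde g}_uu|_{\tilde g}=\frac K{1+K}|d\log\rho_0|_{g_0}$. The function $(3-\Delta)\varphi$ is nonzero and has compact support, so it is not constant. By (\ref{contrast}), for small $\delta$, (\ref{acc}) holds at some point of the slice with $c_*$ a fixed multiple of $\delta$.

Suppose that the solution satisfies $A+B\le\delta_1$ on $[\eta,\eta_1]\subset[\eta_0,\eta_1]$. The lower bound in (\ref{Eineq}) and (\ref{Fineq}) give
\begin{align*}
-\cE'&\le\big(\tfrac32+C(\alpha+\delta_1+m)\big)\cE+Cm\cF,\\
-\cF'&\le\big(-c_0|\beta|+C(\alpha+\delta_1+m)\big)\cF+C\cE .
\end{align*}
Let $c=\frac12\min(\frac14,c_0|\beta|)$. Fix $\alpha\in(0,1]$ and $\delta_1\in(0,\delta_0/2)$ with $C(\alpha+\delta_1)\le c$. Then $z=e^{7\eta/4}\cE+\cF$ satisfies
\[
-z'\le\big(-c+Ce^{-\eta/4}\big)z .
\]
By (\ref{final}), $z(\eta_1)\lesssim\delta$. Therefore
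\[
A_\alpha(\eta)+B_\alpha(\eta)\lesssim\delta e^{-c(\eta_1-\eta)} .
\]
Fix $\delta\ll\delta_1$. By continuity and Lemma \ref{local}, the solution exists on $[\eta_0,\eta_1]$ and slightly beyond $\eta_1$. It is irrotational, it agrees with (\ref{FLRW}) outside a spatially compact set, and its slices are Cauchy hypersurfaces. The data $\cI$ induced at $\eta_0$ satisfy $[\cI]_\alpha\lesssim\delta e^{-c(\eta_1-\eta_0)}$ by Lemma \ref{prod}. Taking $\eta_1$ large proves (iii).

\subsection{Conclusion}

Theorem \ref{sharp} is proved. To justify Remark \ref{iff}, note that $a\Div_{\tilde g}u$ and $a^2\nabla^{\tilde g}_uu$ are smooth functions of $(\bh,\psi,\psi',\nabla\psi)$. At the origin they equal $3\cH$ and $0$. By (\ref{peq}), every small solution therefore satisfies $|\nabla^{\tilde g}_uu|_{\tilde g}\lesssim(A+B)\Div_{\tilde g}u$.

\section{Appendix}

The Hessian of $\log a$ with respect to $g$ is $\cH'\delta^0_\mu\delta^0_\nu-\cH\Gamma^0_{\mu\nu}$. So the conformal transformation law of the Ricci tensor gives
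\begin{align}\label{conf}
\begin{split}
\Ric(a^2g)_{\mu\nu}={}&\Ric(g)_{\mu\nu}+2\cH\Gamma^0_{\mu\nu}+2(\cH^2-\cH')\delta^0_\mu\delta^0_\nu\\
&+\big(\cH\Gamma^0-(\cH'+2\cH^2)g^{00}\big)g_{\mu\nu}.
\end{split}
\end{align}

\begin{lemma}\label{lin}
For $\cH=1$ and $\cH'=0$, the linearization at $h=0$ of the left side of (\ref{R1}) is $\frac12(h''+2h'+Lh)$.
\end{lemma}
\begin{proof}
We compute to first order in $h$, and write $\Gamma_\mu=g_{\mu\lambda}\Gamma^\lambda$. The variation of $\Ric(g)$ is $\frac12\Delta_Lh+\nabla_{(\mu}\Gamma_{\nu)}$, where
\[
(\Delta_Lh)_{\mu\nu}=h''_{\mu\nu}-\Delta h_{\mu\nu}-2\bar R_{\mu\lambda\nu\sigma}h^{\lambda\sigma}+\bar R_\mu{}^\lambda h_{\lambda\nu}+\bar R_\nu{}^\lambda h_{\mu\lambda}
\]
is the Lichnerowicz operator of $\bar g$. Moreover,
\[
2\Gamma^0_{\mu\nu}=h'_{\mu\nu}-2\nabla_{(\mu}h_{\nu)0},\qquad\Gamma^0=-\Gamma_0,\qquad g^{00}=-1-h_{00}.
\]
Hence the variation of (\ref{conf}) is
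\[
\tfrac12(\Delta_Lh)_{\mu\nu}+h'_{\mu\nu}+2h_{\mu\nu}+\nabla_{(\mu}Z_{\nu)}-Z_0\,\bar g_{\mu\nu}.
\]
The last two terms cancel in (\ref{R1}). The curvature of $\bar g$ is purely spatial, with $\bar R_{ikjl}=\gamma_{il}\gamma_{kj}-\gamma_{ij}\gamma_{kl}$ and $\bar R_{ij}=-2\gamma_{ij}$. So the curvature terms of $\Delta_Lh$ in the components $00$, $0i$ and $ij$ are
\[
0,\qquad-2h_{0i},\qquad-6h_{ij}+2(\gamma^{kl}h_{kl})\gamma_{ij}.
\]
Adding $4h$ gives the numbers in (\ref{masses}).
\end{proof}

\begin{lemma}\label{coercive}
For $h\in H^1$, $\langle Lh,h\rangle\ge\max\big(\|h\|^2_{L^2},\frac13\|\nabla h\|_{L^2}^2\big)$.
\end{lemma}
\begin{proof}
The four parts of $h$ in (\ref{masses}) lie in parallel orthogonal subbundles. Only the trace free spatial part $\tau$ needs an argument, for which we use Koiso's identity \cite{Ko}. Commuting derivatives gives $\nabla^i\nabla_j\tau_{ik}=\nabla_j\nabla^i\tau_{ik}-3\tau_{jk}$. Integrating by parts,
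\[
0\le\frac12\int|\nabla_i\tau_{jk}-\nabla_j\tau_{ik}|^2=\|\nabla\tau\|_{L^2}^2-\|\Div\tau\|_{L^2}^2-3\|\tau\|_{L^2}^2 .
\]
Thus $\|\nabla\tau\|_{L^2}^2-2\|\tau\|_{L^2}^2\ge\frac13\|\nabla\tau\|_{L^2}^2\ge\|\tau\|_{L^2}^2$.
\end{proof}

\end{document}
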